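\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}\newcommand{\F}{\mathcal F}\newcommand{\Pa}{\mathcal P}
\newcommand{\e}{\varepsilon}\newcommand{\ex}{\mathrm e}\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}\newcommand{\1}{\mathbf 1}\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title{Emergence of Brownian motion from the repulsive loop soup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the random walk loop soup on $\Z^d$, $d\ge3$, with an on-site repulsion of arbitrary fixed strength. This is the classical field model of the lattice Bose gas. We prove that at high density its infinite loops converge, under diffusive scaling, to a non-degenerate Brownian motion. The proof rests on an exact identity, valid for every interaction, which equates the resolvent of the loops with that of a Markov chain.
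\end{abstract}
\maketitle

\section{Introduction}
Feynman \cite{Fey} proposed that Bose--Einstein condensation is signalled by infinite loops in the path representation of the gas. For the ideal gas these loops are well understood. They appear above the critical density \cite{Sut}, and they are described by Sznitman's random interlacements \cite{Szn}, see \cite{AFY}. Vogel \cite{Vog} derived the interlacements from the finite volume Bose soup, for the free and the mean-field gas, and Dickson and Vogel \cite{DV} treated the HYL interaction. In these results an infinite loop is a free random walk or a Brownian motion.

None of these interactions sees the shape of the paths. In \cite{Vog} the picture is conjectured to be universal, and interactions which depend on the geometry are singled out as the difficult case. For such an interaction a loop feels its own past and all other loops, so one cannot expect it to be a free random walk. The question is whether it behaves like one on large scales. We answer this for the following model.

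Let $\P^t_{x,y}$ be the unnormalised bridge measure of the random walk on $\Z^d$ which crosses each bond at rate one. The \emph{Markovian loop soup} \cite{LJ} is the Poisson point process with intensity $\sum_x\int_0^\infty t^{-1}\P^t_{x,x}\,\dd t$. Writing $L_x$ for the total time its loops spend at $x$, we reweight it by
\begin{equation}\label{eq:int}
\exp\Big(-\lambda\sum_x(L_x-\rho)^2\Big),\qquad \lambda\in(0,\infty],\quad\rho>0 .
\end{equation}
This is a repulsion of strength $\lambda$ between all pairs of paths, at chemical potential $2\lambda\rho$. The case $\lambda=\infty$ conditions on $L_x=\rho$ at every site, a local version of the conditioning in \cite{Vog}. The model is Symanzik's representation of the complex $|\varphi|^4$ field \cite{Sym,BFS}, and it arises as the classical limit of the interacting lattice Bose gas \cite{FKSS}.

Our main result, Theorem \ref{thm:main}, is an invariance principle. For every $d\ge3$, every $\lambda$ and all large $\rho$, an infinite loop $(X_t)$ satisfies
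\[
\big(\sqrt\e\,X_{t/\e}\big)_{t\ge0}\ \Longrightarrow\ \text{Brownian motion}\qquad\text{as }\e\downarrow0 .
\]
The parameters $\lambda$ and $\rho$ stay fixed in this limit. The convergence holds even conditionally on the past of the loop and on the number of times the soup crosses each bond.

Earlier results on spatially interacting soups concern existence. Quitmann and Taggi \cite{QT} proved that macroscopic loops occur in a large class of such soups on tori of dimension $d\ge3$. K\"onig \cite{Kon} expressed the free energy of the interacting gas by a variational formula involving loops and interlacements. A proof of condensation for dilute hard spheres is given in the recent preprint \cite{OAI}. The closest result on the shape of infinite loops is due to Elboim and Sly \cite{ES}. By a multiscale induction they proved that the infinite cycles of the interchange process are diffusive for $d\ge5$. We know of no previous scaling limit for the infinite loops of a soup with a spatial interaction of fixed strength, in any dimension. Our method is different from that of \cite{ES} and covers $d=3$, where a path meets its distant past on every scale.

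The proof has three parts. Given the edges traversed by the soup, the loops are obtained by matching incoming with outgoing edges uniformly at each site. We first show that, once most finite loops are deleted, the position of a loop at a geometric time has \emph{exactly} the law of a Markov chain (Theorem \ref{thm:res}). This removes the self-interaction. The chain lives on a degenerate, non-reversible random graph, and the second part is its homogenisation. So far only one-time distributions are controlled. In the third part we exchange the past of the loop with the past of another infinite loop, which yields independent increments.

Section \ref{sec:res} contains the results and Section \ref{sec:set} the set-up. In Section \ref{sec:dis} we discuss the origin of the methods and what is left open. The proofs are in Section \ref{sec:proofs}, and the Appendix lists the notation.

\section{Results}\label{sec:res}
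We parametrise loops by their number of jumps, so that holding times can be integrated out. As usual for the Bose gas, we select the infinite volume state by a vanishing external field $h$, which creates open paths.

Let $\T$ be the $d$-dimensional torus of even side length $N$. A configuration has $m(x,y)$ labelled directed edges from $x$ to $y$ for each ordered pair of neighbours. It also has $a_x$ sources and $b_x$ sinks at each site, subject to
\[
n_x:=a_x+\sum_ym(y,x)=b_x+\sum_ym(x,y).
\]
Its probability is proportional to
\begin{equation}\label{eq:weight}
\prod_{(x,y)}\frac1{m(x,y)!}\prod_x\frac{h^{a_x+b_x}}{a_x!\,b_x!}\,W(n_x),\qquad
W(n)=\int_0^\infty s^n\ex^{-2ds-\lambda(s-\rho)^2}\dd s,
\end{equation}
with $W(n)=\rho^n$ if $\lambda=\infty$. At each site, the $n_x$ incoming edges and sources are then matched with the $n_x$ outgoing edges and sinks by an independent uniform bijection. This splits the edges into closed loops and open paths. The result is the jump structure of the soup \eqref{eq:int} in the field $h$, see \cite{BFS,LJ}. We take \eqref{eq:weight} as the definition.

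Let $\P$ be any subsequential local limit as first $N\to\infty$ and then $h\downarrow0$. Such limits exist, and have no sources or sinks, by Lemma \ref{lem:apriori}. A sample from $\P$ is a directed multigraph $G$ on $\Z^d$ together with a permutation $\pi$ of its edges. The orbits of $\pi$ are the \emph{loops}, and $G_\infty$ is the union of the infinite ones. We write $e^-$ and $e^+$ for the tail and the head of an edge $e$.

The law $\P^*$ of a typical infinite loop is the Palm measure
\[
\E^*[\Phi]=\frac{\E\big[\sum_{e\in G_\infty,\,e^-=0}\Phi(G,\pi,e)\big]}{\E\big[\#\{e\in G_\infty: e^-=0\}\big]} .
\]
Under $\P^*$, let $X_t=(\pi^te)^-$ for $t\in\Z$, interpolated linearly, and put $X^\e_t=\sqrt\e\,X_{t/\e}$. Let $\Pa$ be the $\sigma$-algebra generated by $G$ and the past $(\pi^te)_{t\le0}$.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $\lambda\in(0,\infty]$. There is $\rho_0=\rho_0(d,\lambda)$ such that for all $\rho\ge\rho_0$ infinite loops exist $\P$-almost surely, and the following holds. There is a positive definite matrix $D$, which is a translation invariant function of $G$, such that for every bounded continuous $F\colon C([0,\infty),\R^d)\to\R$
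\[
\E^*\big[F(X^\e)\,\big|\,\Pa\big]\ \longrightarrow\ \mathbf E\big[F(D^{1/2}B)\big]\qquad\text{in }L^1(\P^*)\text{ as }\e\downarrow0 .
\]
Here $\mathbf E$ averages over a standard Brownian motion $B$ only.
\end{theorem}

\begin{remark}
The matrix $D$ is constant on each ergodic component of $\P$. If $\P$ is ergodic, lattice symmetry makes $D$ a deterministic multiple of the identity. By \eqref{eq:lap} below, this is the case whenever the corresponding spin state is ergodic, which is known for $\lambda=\infty$ \cite{FP}.
\end{remark}

The second result is the identity behind the proof. It involves no assumption on the graph, and hence none on the interaction.

\begin{theorem}\label{thm:res}
Let $G$ be a countable directed multigraph in which every vertex has equal and finite in- and out-degree. Let $\pi$ be obtained from independent uniform matchings at the vertices, and let $z\in(0,1)$. Keep every infinite loop, and keep each finite loop $c$ independently with probability $1-z^{|c|}$, where $|c|$ is its number of edges. Let $H$ be the union of the kept loops. Let $P_H$ be the Markov kernel which moves from $e\in H$ to a uniformly chosen edge of $H$ with tail $e^+$. Then for all $e,e'\in H$
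\begin{equation}\label{eq:res}
\E\Big[\sum_{t\ge0}z^t\,\1\{\pi^te=e'\}\,\Big|\,H\Big]=\sum_{t\ge0}z^tP_H^t(e,e') .
\end{equation}
\end{theorem}

\section{Notation and set-up}\label{sec:set}
\subsection{Stationary fields}
Distances are taken in the maximum norm, $B(x,r)$ is the closed ball, and $\mathbf e_1,\dots,\mathbf e_d$ are the unit vectors. A \emph{bond} is an unordered pair of neighbours. Sites at distance one are \emph{$*$-adjacent}. We write $g=(-\Delta)^{-1}$ for the Green function of $\Z^d$. For $d\ge3$ we have $g(x)\le C(1+|x|)^{2-d}$ and $\nabla g\in\ell^2(\Z^d)$.

Translations $\tau_x$ preserve $\P$, and a field is \emph{stationary} if $f(x)=f(0)\circ\tau_x$. Conditional expectation given the invariant $\sigma$-algebra $\I$ is denoted by $\E_\I$. We often use the mass transport principle $\E_\I[f\circ\tau_x]=\E_\I[f]$.

Given $G$, the matchings are independent and uniform, as this property passes to local limits. Consequently every invariant event of $(G,\pi)$ agrees almost surely with an event in $\sigma(G)$. Indeed, it can be approximated by a local event and by a distant translate of that event, and these two are independent given $G$.

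\subsection{The spin representation}
Let $\nu(\dd\varphi)=\ex^{-\lambda(|\varphi|^2-\rho)^2}\dd^2\varphi$ on $\mathbb C=\R^2$. For $\lambda=\infty$, let $\nu$ be uniform on the circle $|\varphi|^2=\rho$. Write $\varphi=\varphi^\parallel+\ii\varphi^\perp$, and let $\langle\cdot\rangle$ be the expectation for the probability measure proportional to
\[
\exp\Big(-\sum_{\{x,y\}}|\varphi_x-\varphi_y|^2+2h\sum_x\varphi_x^\parallel\Big)\prod_{x\in\T}\nu(\dd\varphi_x).
\]
Expanding in powers of $\varphi_x\bar\varphi_y$, $h\varphi_x$ and $h\bar\varphi_x$ gives \eqref{eq:weight}. Hence, on the torus,
\begin{equation}\label{eq:lap}
\E\prod_{(x,y)}z_{xy}^{m(x,y)}=\Big\langle\exp\sum_{(x,y)}(z_{xy}-1)\varphi_x\bar\varphi_y\Big\rangle .
\end{equation}
One can also expand in the components $\varphi^j=v_j\cdot\varphi$ for an orthonormal basis $v_1,v_2$ of $\R^2$. The average of $\varphi^{j_1}\cdots\varphi^{j_{2n}}$ over the circle $|\varphi|^2=s$ is $s^n/(2^nn!)$ times the number of pairings of the $2n$ factors that match equal indices. Both expansions therefore give the same unoriented loops and paths, with a factor $2$ for each. For a loop, this factor counts orientations in the first expansion and indices in the second. We record two standard consequences, see \cite{BFS,LT,QT}.
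\begin{enumerate}
\item[(a)] Given the unoriented loops and paths, their orientations are independent and uniform.
\item[(b)] Independently, give each closed loop a uniform index in $\{1,2\}$, and each open path the index $j$ with probability $(v_j^\parallel)^2$. If $m^j(b)$ counts the edges with index $j$ on the bond $b$, in either direction, then
\begin{equation}\label{eq:index}
\E\prod_bz_b^{m^j(b)}=\Big\langle\exp\sum_{b=\{x,y\}}2(z_b-1)\varphi^j_x\varphi^j_y\Big\rangle .
\end{equation}
\end{enumerate}

\subsection{Colours and marks}\label{sec:col}
On the torus, colour each open path red or blue by an independent fair coin. Closed loops get no colour. We pass to a further subsequence along which the coloured configuration converges, and still write $\P$ for the limit. There the red edges form a union of infinite loops, and so do the blue edges. Let $G'$ be $G$ without its red edges.

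On the torus, each admissible colouring has probability $2^{-\sum_xa_x}$, whatever the matchings are. So given $G$ and the red paths, the matchings of the remaining edges are independent and uniform. This also passes to the limit. We thus have two pairs
\[
(\Gamma,\F)=\big(G,\ \sigma(G)\big)\qquad\text{and}\qquad(\Gamma,\F)=\big(G',\ \sigma(G,\text{red loops})\big).
\]
In both, $\Gamma$ is $\F$-measurable and its matchings are independent and uniform given $\F$. From now on, $(\Gamma,\F)$ is either pair.

Attach independent uniform marks in $(0,1)$ to the edges. For $\e\in[0,\frac12]$ put $z=1-\e$. Keep the infinite loops of $\Gamma$, and those finite loops which carry a mark below $\e$. For $\e>0$ this is the procedure of Theorem \ref{thm:res}. By Lemma \ref{lem:geo} the kept edges have a unique infinite component, which we call $\Gamma^\e$. Its vertex set is $V^\e$, its edge multiplicities are $m^\e(x,y)$ and its out-degrees are $n^\e(x)$. As $\e\downarrow0$, the graphs $\Gamma^\e$ decrease to $\Gamma^0=\Gamma_\infty$. The currents of $\Gamma^\e$ are
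\[
J_i^\e(x)=m^\e(x,x+\mathbf e_i)-m^\e(x+\mathbf e_i,x).
\]

\subsection{Some known results}
The first two statements below are Gaussian domination \cite{FSS} and the chessboard estimate \cite{FILS}. They hold for any single-site measure, and so in the presence of $h$. For the third, see \cite[Lemma 2.1]{DP} and \cite{Tim}.

\begin{proposition}\label{prop:known}
\begin{enumerate}
\item If $v\in\R^2$ is a unit vector and $\sum_{x\in\T}f(x)=0$, then $\langle\exp\sum_xf(x)\,v\cdot\varphi_x\rangle\le\exp\big(\frac14(f,(-\Delta_\T)^{-1}f)\big)$.
\item For functions $F_x\ge0$ we have $\langle\prod_xF_x(\varphi_x)\rangle\le\prod_x\langle\prod_yF_x(\varphi_y)\rangle^{1/|\T|}$.
\item Let $K\subset\Z^d$ be finite and $*$-connected. The sites which are $*$-adjacent to $K$ and lie in the infinite component of $\Z^d\setminus K$ form a connected set.
\end{enumerate}
\end{proposition}

\section{Discussion}\label{sec:dis}
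\subsection{The origin of the methods}
Theorem \ref{thm:res} is a relative of the BEST theorem \cite{AEB}, which counts Eulerian circuits by a determinant. Identities between resolvents and history-dependent walks also occur for quantum network models \cite{BCC}. We have not seen \eqref{eq:res} before.

The other tools have a longer history. Colouring loops by spin components is taken from \cite{LT,QT}, and the tree argument in Lemma \ref{lem:geo} follows R\'ath \cite{Rath}. Lemma \ref{lem:four} uses the forward--backward martingales of Lyons and Zheng \cite{LZ}. Stream tensors were used to homogenise divergence-free drifts in \cite{Oel,AM,KT}. Those results do not apply directly, as our graph has holes and changes with $\e$. Lemma \ref{lem:erg} is in the spirit of the indistinguishability theorem of Lyons and Schramm \cite{LS}.

\subsection{The quantum gas}
In the Bosonic soup of \cite{Vog}, cut every loop into legs of duration $\beta$ and regard each leg as a directed edge. The interaction of the quantum gas depends only on the collection of legs, so given the legs, the matchings are uniform. Theorem \ref{thm:res} therefore holds for the quantum lattice gas with any interaction.

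We do \emph{not} prove Theorem \ref{thm:main} for the quantum gas. Its interaction acts at equal imaginary times, so single loops cannot be reversed, and Gaussian domination is not available. Beyond uniform matchings and nearest-neighbour steps, our proof uses the model only through Lemmas \ref{lem:apriori} and \ref{lem:geo}. Their quantum analogues are the missing input.

\subsection{Interlacements}
Theorem \ref{thm:main} shows that each infinite loop has the large scale law of a trajectory of Brownian interlacements. We do not determine the joint law of several loops. We also do not treat densities close to the critical one.

\section{Proofs}\label{sec:proofs}
We first prove Theorem \ref{thm:res}. We then state four technical results and deduce Theorem \ref{thm:main} from them. Their proofs are in Section \ref{sec:tech}.

\subsection{Proof of Theorem \ref{thm:res}}
Consider a uniform random $n\times n$ permutation matrix. Its entries have mean $1/n$. Its minors of order two or more have mean zero, because exchanging two rows preserves the law and changes their sign. So the mean of each minor is the corresponding minor of the matrix with all entries equal to $1/n$.

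Fix a finite set $\Lambda$ of vertices. From the edges with tail in $\Lambda$, remove the loops that lie inside $\Lambda$ and are not kept. Call the remaining set $H_\Lambda$, and let $n(x)$ count its edges with tail $x$. Define matrices indexed by $H_\Lambda$:
\[
\pi_\Lambda(e,e')=\1\{e'=\pi e\},\qquad P_\Lambda(e,e')=\frac{\1\{e'^-=e^+\}}{n(e'^-)} .
\]
Condition on the removed loops. All other loops inside $\Lambda$ have been kept. Relative to independent uniform matchings of the remaining edges, the conditional law therefore has a density proportional to
\[
\prod_{c}(1-z^{|c|})=\det(I-z\pi_\Lambda),
\]
where $c$ runs over the remaining loops inside $\Lambda$.

Write $\E_0$ for the expectation under the uniform matchings. Under $\E_0$, the matrix $\pi_\Lambda$ consists of independent blocks, one for each vertex, in disjoint rows and columns. Each block is a submatrix of a uniform permutation matrix. Any minor of $I-z\pi_\Lambda$ is a linear combination of products which contain at most one minor of each block. Its mean is thus the corresponding minor of $I-zP_\Lambda$. By Cramer's rule,
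\[
\E\big[(I-z\pi_\Lambda)^{-1}\,\big|\,H_\Lambda\big]=\frac{\E_0[\operatorname{adj}(I-z\pi_\Lambda)]}{\E_0[\det(I-z\pi_\Lambda)]}=(I-zP_\Lambda)^{-1}.
\]
Multiply the $(e,e')$ entry by $\1\{e,e'\in H_\Lambda\}$ and by a bounded function of the intersection of $H_\Lambda$ with a fixed finite set. Take expectations and let $\Lambda$ exhaust the graph. On each finite set, $H_\Lambda$ eventually equals $H$, and all entries are bounded by $(1-z)^{-1}$. Dominated convergence gives \eqref{eq:res}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Throughout, $d\ge3$ and $\rho\ge\rho_0(d,\lambda)$. The first two lemmas describe the graphs $\Gamma^\e$.

\begin{lemma}\label{lem:apriori}
The local limits in Sections \ref{sec:res} and \ref{sec:col} exist along subsequences and have no sources or sinks. The degrees of $G$ have all moments. For each $p<\infty$ there is $C_p$ such that for all $\e\in[0,\frac12]$, all $i$ and all finitely supported $A\colon\Z^d\to\R$
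\begin{equation}\label{eq:cur}
\Big\|\sum_xA(x)J_i^\e(x)\Big\|_p\le C_p\|A\|_{\ell^2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:geo}
Almost surely some site is visited by both a red and a blue loop, and $\Gamma_\infty$ is connected and meets every infinite connected subgraph of $G$. There are a stationary field $\ell(x)$ with all moments and, for each $\e$, a translation covariant map $x\mapsto x^*$ from $\Z^d$ to $V^\e$, with the following properties.
\begin{enumerate}
\item If $x\in V^\e$, then $x^*=x$. For fixed $x$ and all small $\e$, the point $x^*$ is the same as for $\e=0$.
\item If $x$ and $y$ are neighbours, then $x^*$ and $y^*$ are joined inside $B(x,\ell(x))$ by a path in $\Gamma^\e$, when directions are ignored.
\end{enumerate}
\end{lemma}

Let $(Y_t)$ be the Markov chain on $V^\e$ with transition probabilities $m^\e(x,y)/n^\e(x)$. Write $E^\e_x$ for its expectation given the graph. Let $T$ be independent of everything else and equal to $t\ge0$ with probability $\e z^t$.

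\begin{lemma}\label{lem:four}
We have $\E\big[n^\e(0)E^\e_0|Y_t|^4\big]\le Ct^2$ for all $t$ and $\e$.
\end{lemma}

For $k\in\R^d$ set
\[
U_\e(x)=E^\e_{x^*}\big[\ex^{\ii\sqrt\e\,k\cdot Y_T}\big],\qquad x\in\Z^d .
\]

\begin{proposition}\label{prop:hom}
There is an invariant, almost surely positive definite matrix $D^\Gamma$ such that for each $k$, with $u^\Gamma=(1+\frac12k\cdot D^\Gamma k)^{-1}$,
\[
\E\big[n^0(0)\,|U_\e(y)-u^\Gamma|^2\big]\to0\qquad\text{as }\e\downarrow0,
\]
for $y=0$ and for all neighbours $y$ of $0$.
\end{proposition}

We put $D=D^G$ and $u=u^G$. They are invariant functions of $(G,\pi)$, and hence functions of $G$. We write $u'$ for $u^{G'}$. For an edge $e$ with tail $0$, let
\[
f_\e(e)=\e\sum_{t\ge0}z^t\exp\big(\ii\sqrt\e\,k\cdot(\pi^te)^-\big).
\]
In the rest of this subsection, sums over $e$ and $e'$ run over edges with tail $0$. The next lemma transfers the results on the chain to the loops.

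\begin{lemma}\label{lem:transfer}
Let $F_\e(e)$ be $\F$-measurable, with $|F_\e(e)|$ bounded by a fixed variable in $L^2$. Then
\begin{equation}\label{eq:transfer}
\E\sum_{e\in\Gamma_\infty}F_\e(e)\big(f_\e(e)-u^\Gamma\big)\to0 .
\end{equation}
Moreover, the family $(X^\e)$ is tight under $\P^*$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:res} conditionally on $\F$. For $e\in\Gamma^\e$ it gives
\[
\E[f_\e(e)\mid\F,H]=\e+zU_\e(e^+).
\]
As $\Gamma^\e\downarrow\Gamma_\infty$, replacing one of these graphs by the other in the sum changes \eqref{eq:transfer} by $o(1)$. So \eqref{eq:transfer} follows from Proposition \ref{prop:hom}.

For tightness take $\Gamma=G$. Since $G_\infty\subset G^\e$, Theorem \ref{thm:res} and Lemma \ref{lem:four} give
\[
\E^*|X_T|^4\le C\,\E\big[n^\e(0)E_0^\e|Y_T|^4\big]\le C\e^{-2}.
\]
Let $\alpha(t)$ be the norm of $X_t$ in $L^4(\P^*)$. Taking $\e=1/t$ gives $\sum_{s\le2t}\alpha(s)^4\le Ct^3$. Let $\sigma$ be the shift which moves the root to $\pi e$ and translates its tail to the origin. By mass transport, $\sigma$ preserves $\P^*$. Hence $\alpha(t)\le\alpha(s)+\alpha(s+t)$. Averaging over $s\le t$ gives $\alpha(t)^4\le Ct^2$, and Kolmogorov's criterion applies.
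\end{proof}

To pass from one time to the whole path, we use a surgery. For distinct edges $e,e'$ with tail $0$, let $\mathsf s_{ee'}$ exchange their predecessors under $\pi$. This map preserves the law of $\pi$ given $G$. If $e$ and $e'$ lie on distinct infinite loops, they still do after the exchange. In that case the future of $e$ is unchanged, and its past becomes the former past of $e'$.

\begin{lemma}\label{lem:erg}
Under $\P^*$, every $\sigma$-invariant function of $(G,\pi,e)$ is almost surely a translation invariant function of $G$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a bounded local function of the rooted configuration. By the ergodic theorem, the averages of $\Phi$ along the future and along the past of an edge $e\in G_\infty$ converge almost surely to the same limit $\bar\Phi(e)$. This limit is constant on each infinite loop.

Let $e,e'$ have tail $0$ and lie on distinct infinite loops. An infinite loop visits each site finitely often. So after applying $\mathsf s_{ee'}$, the average along the future of $e$ is still $\bar\Phi(e)$, while the average along its past is $\bar\Phi(e')$. As $\mathsf s_{ee'}$ preserves the law, these two limits agree.

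Since $G_\infty$ is connected, $\bar\Phi$ takes the same value on all its edges. It is therefore a translation invariant function of $(G,\pi)$, and hence of $G$. Local functions are dense in $L^2(\P^*)$, so the claim follows.
\end{proof}

The following proposition is the last key step.

\begin{proposition}\label{prop:past}
If $F_\e$ is $\Pa$-measurable and $|F_\e|\le1$, then $\E^*[F_\e(f_\e-u)]\to0$.
\end{proposition}

\begin{proof}
For distinct edges with tail $0$, let
\[
p(e,e')=\P\big(e\in G'_\infty,\ e'\text{ is red}\,\big|\,G,\pi\big),\qquad w(e)=\sum_{e'\ne e}p(e,e')\circ\mathsf s_{ee'} .
\]
The function $p$ vanishes unless $e$ and $e'$ lie on distinct infinite loops. The weight $w$ does not depend on $\e$ and is bounded by the degree of $0$.

Let $F_\e(e,e')$ be $F_\e(e)$ evaluated with the past of $e'$ in place of the past of $e$. The change of variables $\mathsf s_{ee'}$ gives
\begin{equation}\label{eq:swap}
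\E\sum_{e\in G_\infty}F_\e(e)\big(f_\e(e)-u\big)w(e)
=\E\sum_{e\in G'_\infty}\ \sum_{e'\text{ red}}F_\e(e,e')\big(f_\e(e)-u\big).
\end{equation}
On the right, the inner sum of the $F_\e(e,e')$ depends only on $G$, $e$ and the red loops. So \eqref{eq:transfer} for $\Gamma=G'$ shows that \eqref{eq:swap} equals
\begin{equation}\label{eq:swap2}
\E\sum_{e\in G'_\infty}\ \sum_{e'\text{ red}}F_\e(e,e')\,(u'-u)+o(1).
\end{equation}

Let $\bar w$ be the limit of the averages of $w\circ\sigma^t$. By Lemma \ref{lem:erg} it is an invariant function of $G$. Let $R$ be the number of pairs $(e,e')$ at the origin with $e\in G'_\infty$ and $e'$ red. For an invariant event $A\in\sigma(G)$, the same change of variables shows that $\E^*[\bar w\1_A]$ is a positive multiple of $\E[R\1_A]$. By Lemma \ref{lem:geo} and stationarity, this is positive if $\P(A)>0$. Hence $\bar w>0$ almost surely. We also note that
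\begin{equation}\label{eq:shift}
|f_\e\circ\sigma^t-f_\e|\le C(k,t)\sqrt\e .
\end{equation}

\textbf{Step 1: $u'=u$ on $\{R>0\}$.} Take $F_\e=Z$, a bounded invariant function of $G$. By \eqref{eq:shift} and shift invariance, we may replace $w$ by its average over any fixed number of shifts on the left of \eqref{eq:swap}, at a cost $o(1)$. By the ergodic theorem, we may then replace it by $\bar w$. The resulting expression tends to zero by \eqref{eq:transfer} for $\Gamma=G$. So \eqref{eq:swap2} gives $\E[ZR(u'-u)]=0$.

Now replace $k$ by $sk$. Under the measure weighted by $R$, and conditionally on the invariant events of $G$, the mean of $(1+\frac{s^2}2k\cdot D^{G'}k)^{-1}$ equals $(1+\frac{s^2}2k\cdot Dk)^{-1}$ for all $s$. A law on $[0,\infty)$ is determined by its Stieltjes transform, so $k\cdot D^{G'}k=k\cdot Dk$ on $\{R>0\}$.

\textbf{Step 2: removing the weight.} By Step 1, $\E^*[F_\e(f_\e-u)w]\to0$ for every bounded $\Pa$-measurable family. For $t\ge0$ the family $F_\e\circ\sigma^{-t}$ is again $\Pa$-measurable. Applying the statement to it, shifting by $t$ and using \eqref{eq:shift}, we get
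\[
\E^*\big[F_\e(f_\e-u)\,w\circ\sigma^t\big]\to0 .
\]
Averaging over $t$ gives $\E^*[F_\e(f_\e-u)\bar w]\to0$. Finally, replace $F_\e$ by $F_\e\1\{\bar w>\delta\}/\bar w$ and let $\delta\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Infinite loops exist by Lemma \ref{lem:geo}. Let $\Theta_\e$ be $\Pa$-measurable with $|\Theta_\e|\le1$. By tightness, every sequence $\e\downarrow0$ has a subsequence along which $(\Theta_\e,D,X^\e)$ converges in law to some $(\Theta,D,Z)$.

Fix $s\ge0$ and $\kappa>0$, and let $\Phi$ be a bounded continuous function of $(\Theta,D,Z|_{[0,s]})$. Move the root forward by $\lceil s/\e\rceil$ steps. Then $\Phi(\Theta_\e,D,X^\e|_{[0,s]})$ becomes $\Pa$-measurable. Proposition \ref{prop:past}, applied with $\kappa\e$ and $k/\sqrt\kappa$ in place of $\e$ and $k$, yields
\[
\int_0^\infty\ex^{-\kappa t}\,\E\big[\Phi\,\ex^{\ii k\cdot(Z_{s+t}-Z_s)}\big]\dd t=\E\Big[\frac{\Phi}{\kappa+\frac12k\cdot Dk}\Big].
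\]
The integrand is continuous in $t$, so we may invert the Laplace transform:
\[
\E\big[\Phi\,\ex^{\ii k\cdot(Z_{s+t}-Z_s)}\big]=\E\big[\Phi\,\ex^{-tk\cdot Dk/2}\big].
\]
Thus, given $(\Theta,D)$, the process $Z$ is a Brownian motion with covariance $D$. It follows that
\[
\E^*\big[\Theta_\e\big(F(X^\e)-\mathbf EF(D^{1/2}B)\big)\big]\to0 .
\]
To finish, choose $\Theta_\e$ to be the sign of $\E^*[F(X^\e)|\Pa]-\mathbf EF(D^{1/2}B)$.
\end{proof}

\subsection{Proof of the technical results}\label{sec:tech}
We begin with two bounds on the torus, for $0<h\le1/\rho$ and large $\rho$. For $S\subset\T$ and $t_x\in[0,1]$,
\begin{equation}\label{eq:amp}
\Big\langle\exp\sum_{x\in S}\big||\varphi_x|^2-\rho\big|\Big\rangle\le(C_\lambda\rho)^{|S|},\qquad
\Big\langle\exp\sum_xt_x|\varphi_x|^2\Big\rangle\le\ex^{2\rho\sum_xt_x}.
\end{equation}
Both are trivial for $\lambda=\infty$. For $\lambda<\infty$, restricting every spin to the disc of radius $\rho^{-1/2}$ around $\sqrt\rho$ shows that the partition function is at least $(c_\lambda/\rho)^{|\T|}$. Dropping the gradient term in the numerator, we obtain the first bound for $S=\T$. This implies $\langle\prod_y\ex^{|\varphi_y|^2}\rangle^{1/|\T|}\le C_\lambda\rho\,\ex^\rho\le\ex^{2\rho}$. The chessboard estimate, together with Jensen's inequality for the second bound, gives \eqref{eq:amp}.

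\begin{proof}[Proof of Lemma \ref{lem:apriori}]
By \eqref{eq:lap} and \eqref{eq:amp}, $\E\,2^{m(x,y)}\le\ex^{2\rho}$. Also $\E a_x=\E b_x=h\langle\varphi_x^\parallel\rangle\le Ch\sqrt\rho$. This proves the first two assertions.

Let $J(A)=\sum_xA(x)\big(m(x,x+\mathbf e_i)-m(x+\mathbf e_i,x)\big)$ and suppose $\|A\|_{\ell^2}\le\frac12$. In \eqref{eq:lap} take $z_{x,x+\mathbf e_i}=\ex^{A(x)}$ and $z_{x+\mathbf e_i,x}=\ex^{-A(x)}$, and bound the integrand by its modulus. Then
\[
\E\,\ex^{J(A)}\le\Big\langle\exp\sum_x(\cosh A(x)-1)\big(|\varphi_x|^2+|\varphi_{x+\mathbf e_i}|^2\big)\Big\rangle\le\ex^{C\rho}.
\]
The same holds for $-A$. By homogeneity, $\|J(A)\|_p\le C_p\|A\|_{\ell^2}$ for all $A$.

By property (a), the current of $G'$ is the conditional expectation of the current of $G$, given everything except the orientations of the red paths. So it obeys the same bound. Both bounds pass to the limit by Fatou's lemma.

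The limit law, with labels forgotten, is invariant under reversing each finite loop independently with probability $\frac12$. For loops of bounded length this is a local operation, so the invariance is inherited from (a), and the bound on the length can then be removed. Now $\Gamma\setminus\Gamma^\e$ is a union of finite loops, selected without regard to their orientations. Hence the current of $\Gamma^\e$ is a conditional expectation of the current of $\Gamma$, and \eqref{eq:cur} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:geo}]
Call a site \emph{good} if each of its $2d$ bonds carries both a red and a blue edge, and \emph{bad} otherwise. Call a finite set $S$ \emph{thin} if its points are at mutual distance at least $3$ and $\sum_{y\in S}g(x-y)\le C_0$ for all $x\in S$. The constant $C_0=C_0(d)$ is fixed in Step 2. In this proof, $c$ and $C$ depend only on $d$.

\textbf{Step 1: thin sets.} We claim that
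\begin{equation}\label{eq:thin}
\P(\text{all sites of }S\text{ are bad})\le\delta^{|S|}\qquad\text{for all thin }S,
\end{equation}
where $\delta\to0$ as $\rho\to\infty$. Let $\mathcal B$ contain one bond at each site of a subset of $S$. These bonds are disjoint, and we write $V$ for the set of their endpoints. By a union bound and the symmetry of the colours, it suffices to show that
\[
q:=\P(\text{no bond of }\mathcal B\text{ carries a blue edge})\le\ex^{-c\rho|\mathcal B|}.
\]
We estimate $q$ on the torus, as $N\to\infty$ for fixed $h$.

Use (b) with $v_1=(1,1)/\sqrt2$, and identify the blue paths with the open paths of index $1$. Let $K(b)$ count the edges of closed loops on $b$. If $b$ carries no blue edge, then $m^1(b)\le K(b)$. So for $t>0$
\begin{equation}\label{eq:q}
q^2\le\E\,\ex^{2t\sum_{\mathcal B}K(b)}\cdot\E\,\ex^{-2t\sum_{\mathcal B}m^1(b)} .
\end{equation}
Put
\[
Q_1=\frac14\sum_{x\in V}\big||\varphi_x|^2-\rho\big|,\qquad Q_2=\sum_{x\in V}(\varphi_x^\perp)^2,\qquad Q_3=\sum_{\{x,y\}\in\mathcal B}(\varphi^1_x-\varphi_y^1)^2 .
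\]
In the basis $(\parallel,\perp)$, only closed loops receive the index $\perp$, each with probability $\frac12$. By Jensen's inequality and \eqref{eq:index}, the first factor in \eqref{eq:q} is at most
\[
\E\,\ex^{4t\sum_{\mathcal B}m^\perp(b)}\le\big\langle\ex^{(\ex^{4t}-1)Q_2}\big\rangle .
\]
For the second factor, note that $(\varphi^1)^2=\frac12|\varphi|^2+\varphi^\parallel\varphi^\perp\ge\frac14|\varphi|^2-(\varphi^\perp)^2$. Hence
\[
\sum_{\{x,y\}\in\mathcal B}2\varphi_x^1\varphi_y^1\ge\frac\rho2|\mathcal B|-Q_1-Q_2-Q_3 .
\]
With $s=1-\ex^{-2t}$, the second factor is thus at most $\ex^{-s\rho|\mathcal B|/2}\langle\ex^{s(Q_1+Q_2+Q_3)}\rangle$.

The term $Q_1$ is controlled by \eqref{eq:amp}. For the other two we use the following fact, obtained by averaging over a Gaussian vector $f$. If a random vector $\zeta\in\R^n$ satisfies $\langle\ex^{f\cdot\zeta}\rangle\le\ex^{\gamma|f|^2/2}$ for all $f$, then $\langle\ex^{a|\zeta|^2}\rangle\le(1-2a\gamma)^{-n/2}$ for $2a\gamma<1$.

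By Proposition \ref{prop:known}(1), this applies with $\gamma\le C$ to the gradients in $Q_3$, because $\nabla(-\Delta_\T)^{-1}\nabla^*$ is a projection. It also applies to $(\varphi_x^\perp-M)_{x\in V}$, where $M=|\T|^{-1}\sum_x\varphi_x^\perp$. Indeed, the Green function of the torus converges to $g$, and $S$ is thin.

The zero mode $M$ is negligible. Differentiating the partition function twice along a global rotation gives $\langle(2h\sum_x\varphi_x^\perp)^2\rangle=\langle2h\sum_x\varphi_x^\parallel\rangle$. So $M\to0$ in probability as $N\to\infty$. By \eqref{eq:amp}, $\langle\ex^{aM^2}\rangle$ stays bounded for every $a$, and hence tends to $1$.

Thus $\limsup_N\langle\ex^{aQ_j}\rangle\le C^{|\mathcal B|}$ for $j=2,3$ and small $a=a(d)$. Fixing $t=t(d)$ small, H\"older's inequality gives
\[
q^2\le(C_\lambda\rho)^{C|\mathcal B|}\ex^{-s\rho|\mathcal B|/2}.
\]
This proves \eqref{eq:thin}.

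\textbf{Step 2: bad clusters are small.} Let $L_n=10^n$. Say that $x\in L_n\Z^d$ is \emph{$n$-crossed} if a $*$-path of bad sites joins $B(x,L_n)$ to the complement of $B(x,2L_n)$. For $n\ge1$, such a path contains sites at distances $11L_{n-1}$ and $19L_{n-1}$ from $x$. The closest points of $L_{n-1}\Z^d$ to these two sites are $(n-1)$-crossed. They lie in $B(x,2L_n)$ and are at least $7L_{n-1}$ apart. A $0$-crossed point has a bad site within distance one.

Iterating, we find a binary tree of depth $n$ whose $2^n$ leaves are bad sites. It belongs to a deterministic family of at most $C^{2^n}$ such trees. The leaves below a node of level $j$ lie within distance $\frac94L_j$ of it. So two leaves whose last common ancestor has level $j$ are at least $\frac52L_{j-1}$ apart. Since $\sum_j2^jL_{j-1}^{2-d}<\infty$, the leaves form a thin set for a suitable $C_0$.

By \eqref{eq:thin}, a given point is $n$-crossed with probability at most $(C\delta)^{2^n}\le2^{-2^n}$ when $\rho$ is large. Hence the diameter of the bad $*$-cluster of a site has a stretched exponential tail.

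\textbf{Step 3: detours.} A \emph{hole} $F$ is the union of a bad $*$-cluster $K$ and the finite components of $\Z^d\setminus K$. Let $\partial F$ be the set of sites outside $F$ which are $*$-adjacent to $K$. It consists of good sites and contains all neighbours of $F$ outside $F$. It is connected by Proposition \ref{prop:known}(3).

By Step 2 and a union bound, the largest hole containing a given site has a diameter with all moments. If a site of $\partial F$ lies in another hole, then that hole contains $F$, because distinct bad clusters are not $*$-adjacent. So the maximal holes are disjoint, and their boundaries lie outside all holes.

Neighbouring good sites are joined by a blue edge, which belongs to $\Gamma_\infty$. Rerouting lattice paths along the sets $\partial F$ shows that all sites outside the holes are connected in $\Gamma_\infty$. Every infinite connected set contains such a site. This proves the first sentence of the lemma.

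Set $x^*=x$ for $x\in V^\e$. Any other $x$ lies in a maximal hole $F$, and we let $x^*$ be the lexicographically first point of $\partial F$. A site of $V^\e\cap F$ is joined to $\partial F$ by a path of $\Gamma^\e$ inside $F\cup\partial F$, because $\Gamma^\e$ is infinite and connected. So (1) and (2) hold if $\ell(x)$ is one plus the largest diameter of $F\cup\partial F$, over maximal holes $F$ which contain $x$ or a neighbour of $x$.
\end{proof}

The two remaining proofs use a stream tensor. By \eqref{eq:cur}, the map $A\mapsto\sum_xA(x)J_i^\e(x)$ extends continuously from $\ell^2$ to $L^p$. As $\nabla g\in\ell^2$, we may define the stationary fields
\[
\Psi^\e_{ij}(x)=\sum_y\big(g(x-y)-g(x+\mathbf e_j-y)\big)J_i^\e(y)-\delta_{ij}\,m^\e(x,x+\mathbf e_i).
\]
They are bounded in each $L^p$, uniformly in $\e$. Approximating $\nabla g$ by finitely supported functions shows that $\Psi^\e\to\Psi^0$ in each $L^p$. Since $-\Delta g=\delta_0$,
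\begin{equation}\label{eq:stream}
\hat b_i^\e(x):=m^\e(x-\mathbf e_i,x)-m^\e(x+\mathbf e_i,x)=\sum_j\big(\Psi^\e_{ij}(x)-\Psi^\e_{ij}(x-\mathbf e_j)\big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:four}]
We drop the index $\e$ and fix a coordinate $i$. In- and out-degrees agree, so the environment seen from $Y_t$ is stationary under the measure weighted by $n(0)$. The reversed chain has transition probabilities $m(y,x)/n(x)$.

The $i$-th coordinate of $Y_t$ is a martingale with bounded increments plus $\sum_{s<t}(b/n)(Y_s)$, where $b(x)=m(x,x+\mathbf e_i)-m(x,x-\mathbf e_i)$. Let $\mu(x)=m(x,x+\mathbf e_i)+m(x+\mathbf e_i,x)$. Then $b(x)-\hat b_i(x)=\mu(x)-\mu(x-\mathbf e_i)$. By \eqref{eq:stream}, $b$ is therefore the divergence of a stationary flow on the bonds of $\Z^d$, with all moments bounded uniformly in $\e$.

Reroute the flow through each bond $\{x,y\}$ along a path from $x^*$ to $y^*$ as in Lemma \ref{lem:geo}, chosen covariantly. As $b$ vanishes outside $V^\e$, the divergence does not change. As $\ell$ has all moments, the new flow still has uniformly bounded moments. It is supported on bonds that carry an edge of $\Gamma^\e$. Dividing by the number of such edges, we get a stationary antisymmetric field $\eta$, bounded in each $L^p$, with
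\[
b(x)=\sum_y\big(m(x,y)+m(y,x)\big)\eta(x,y).
\]
Put $A(x)=\sum_ym(x,y)\eta(x,y)/n(x)$ and $A^*(x)=\sum_ym(y,x)\eta(x,y)/n(x)$, so that $b/n=A+A^*$. Then
\[
M_t=\sum_{s<t}\big(\eta(Y_s,Y_{s+1})-A(Y_s)\big),\qquad M_t^*=\sum_{s<t}\big(\eta(Y_{s+1},Y_s)-A^*(Y_{s+1})\big)
\]
are a forward and a backward martingale, with stationary increments bounded in $L^4$. By antisymmetry,
\[
\sum_{s<t}(b/n)(Y_s)=-M_t-M_t^*+A^*(Y_0)-A^*(Y_t).
\]
Burkholder's inequality gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hom}]
Put $\theta=\sqrt\e\,k$ and $U=U_\e$. Sums over $y$ run over the neighbours of $0$, and we abbreviate $m^\e_y=m^\e(0,y)$ and $n^\e=n^\e(0)$. We omit the superscript when $\e=0$. The function $U$ satisfies $|U|\le1$ and
\begin{equation}\label{eq:bloch}
U(x+x')=\ex^{\ii\theta\cdot x}\,U(x')\circ\tau_x .
\end{equation}
Let $\xi_\e(x)=(U(x)-U(0))/\sqrt\e$. Conditioning on the first step of the chain gives
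\begin{equation}\label{eq:pde}
z\sum_ym_y^\e\,\xi_\e(y)=\sqrt\e\,n^\e\,\big(U(0)-1\big).
\end{equation}
Both sides vanish if $0\notin V^\e$.

\textbf{Step 1: weak limits.} By mass transport and the equality of in- and out-degrees, $\E\sum_ym_y^\e(|U(y)|^2-|U(0)|^2)=0$. Multiplying \eqref{eq:pde} by $\overline{U(0)}$ and taking real parts, we therefore get
\begin{equation}\label{eq:energy}
\frac z2\,\E\sum_ym_y^\e|\xi_\e(y)|^2+\E\big[n^\e|U(0)|^2\big]=\re\E\big[n^\e U(0)\big].
\end{equation}
So the increments of $\xi_\e$ along edges of $\Gamma^\e$ are bounded in $L^2$. Recall that $U(x)=U(x^*)$. By Lemma \ref{lem:geo}(2) and H\"older's inequality, $\xi_\e(x)$ is bounded in $L^r$ for every $x$ and every $r<2$.

Along a subsequence, $U(0)$ converges weakly to a bounded variable $u$, and each $\xi_\e(x)$ converges weakly in these spaces to some $\xi(x)$. Since $U(y)-U(0)\to0$ in $L^1$, \eqref{eq:bloch} shows that $u$ is invariant.

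Call a random function $\Phi$ on $\Z^d$ a \emph{harmonic cocycle} if
\begin{gather*}
\Phi(x+x')=\Phi(x)+\Phi(x')\circ\tau_x,\qquad \Phi(x)=\Phi(x^*),\qquad\sum_ym_y\Phi(y)=0,\\
\E_\I\sum_ym_y|\Phi(y)|^2<\infty,\qquad\E_\I|\Phi(x)|^r<\infty\quad\text{for all }r<2,
\end{gather*}
where $x^*$ is taken for $\e=0$. Its \emph{slope} is the invariant vector $a\in\mathbb C^d$ with $\E_\I\Phi(x)=a\cdot x$. By \eqref{eq:bloch}, \eqref{eq:pde}, \eqref{eq:energy} and Lemma \ref{lem:geo}(1), $\xi$ is a harmonic cocycle. Since $\E_\I\xi_\e(x)=\e^{-1/2}(\ex^{\ii\theta\cdot x}-1)\E_\I U(0)$, its slope is $\ii uk$.

\textbf{Step 2: the averaged equation.} By mass transport and Taylor's formula,
\begin{align*}
\sqrt\e\,\E_\I\sum_ym_y^\e\xi_\e(y)&=\E_\I\Big[U(0)\sum_ym^\e(-y,0)\big(\ex^{\ii\theta\cdot y}-1\big)\Big]\\
&=\E_\I\Big[U(0)\Big(\ii\theta\cdot\hat b^\e(0)-\frac12\sum_ym^\e(-y,0)(\theta\cdot y)^2\Big)\Big]+O(\e^{3/2}),
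\end{align*}
with an error in $L^1$. By \eqref{eq:stream}, mass transport and \eqref{eq:bloch},
\[
\E_\I\big[U(0)\hat b_i^\e(0)\big]=\sum_j\E_\I\big[\Psi^\e_{ij}(0)\big(U(0)-\ex^{-\ii\theta_j}U(\mathbf e_j)\big)\big].
\]
The last bracket equals $-\sqrt\e\,\big(\xi_\e(\mathbf e_j)-\ii k_jU(\mathbf e_j)\big)+O(\e)$. We insert this into \eqref{eq:pde} and let $\e\downarrow0$. Products converge weakly, because $\Psi^\e$ and $m^\e$ converge strongly in every $L^p$. Writing $\Psi_{ij}=\Psi^0_{ij}(0)$, we obtain
\begin{equation}\label{eq:macro}
(u-1)\,\E_\I n=-\ii\sum_{i,j}k_i\,\E_\I\big[\Psi_{ij}\big(\xi(\mathbf e_j)-\ii uk_j\big)\big]-\frac u2\,\E_\I\sum_ym_y(k\cdot y)^2 .
\end{equation}

\textbf{Step 3: an energy identity.} We claim that every harmonic cocycle $\Phi$ with slope $a$ satisfies
\begin{equation}\label{eq:id}
\E_\I\sum_ym_y|\Phi(y)|^2=\E_\I\sum_ym_y|a\cdot y|^2-2\re\sum_{i,j}\bar a_i\,\E_\I\big[\Psi_{ij}\big(\Phi(\mathbf e_j)-a_j\big)\big].
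\end{equation}
We work on a fixed ergodic component. By the ergodic theorem, the gradients of $x\mapsto\Phi(\lfloor Rx\rfloor)/R$, suitably interpolated, are locally bounded in $L^r$ for $r<2$ and converge weakly to $a$. Fix $q\in(2,\frac{2d}{d-2})$. By Rellich's theorem there are constants $c_R$ such that $\Phi_R=(\Phi-c_R)/R$ satisfies
\begin{equation}\label{eq:rell}
\Phi_R(\lfloor Rx\rfloor)\to a\cdot x\qquad\text{in }L^q_{\mathrm{loc}}(\R^d),\text{ almost surely.}
\end{equation}
Let $\zeta$ be smooth and compactly supported with $\int\zeta=1$. Since $\Phi$ is harmonic, and in- and out-degrees agree, summation by parts gives
\begin{multline*}
R^{-d}\sum_x\zeta\big(\tfrac xR\big)\sum_ym(x,x+y)|\Phi(x+y)-\Phi(x)|^2\\
=R^{2-d}\sum_x|\Phi_R(x)|^2\sum_ym(x-y,x)\Big(\zeta\big(\tfrac{x-y}R\big)-\zeta\big(\tfrac xR\big)\Big).
\end{multline*}
The left side tends to the left side of \eqref{eq:id}.

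On the right we expand $\zeta$ to second order. We use \eqref{eq:rell}, and the fact that a rescaled stationary field in $L^p$ converges weakly in $L^p_{\mathrm{loc}}$ to its mean. The remainder of the expansion tends to zero. The second order term tends to
\[
\frac12\sum_y\E_\I[m_y]\int|a\cdot x|^2(y\cdot\nabla)^2\zeta\,\dd x=\E_\I\sum_ym_y|a\cdot y|^2 .
\]
Let $\nabla_j$ be the forward difference in direction $j$. By \eqref{eq:stream}, the first order term is
\[
-R^{1-d}\sum_{x,i}|\Phi_R(x)|^2\,\hat b_i(x)\,\partial_i\zeta\big(\tfrac xR\big)
=R^{1-d}\sum_{x,i,j}\Psi^0_{ij}(x)\,\nabla_j\Big(|\Phi_R|^2\,\partial_i\zeta\big(\tfrac\cdot R\big)\Big)(x).
\]
Here $R\nabla_j|\Phi_R|^2(x)=\re\big[\big(\bar\Phi_R(x)+\bar\Phi_R(x+\mathbf e_j)\big)\nabla_j\Phi(x)\big]$. The stationary field $\Psi^0_{ij}\nabla_j\Phi$ lies in $L^r$ for all $r<2$, and in particular for the exponent conjugate to $q$. So the first order term tends to
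\[
\sum_{i,j}\int\Big(2\re\big(\overline{a\cdot x}\;\E_\I[\Psi_{ij}\Phi(\mathbf e_j)]\big)\,\partial_i\zeta+|a\cdot x|^2\,\E_\I[\Psi_{ij}]\,\partial_i\partial_j\zeta\Big)\dd x .
\]
Integration by parts turns this into the last term of \eqref{eq:id}, which proves the claim.

\textbf{Step 4: identification of the limit.} If $\E_\I\sum_ym_y|\Phi(y)|^2=0$, then $\Phi$ is constant on the connected graph $\Gamma_\infty$. As $\Phi(x)=\Phi(x^*)$ and $\Phi(0)=0$, it then vanishes identically. By \eqref{eq:id}, a harmonic cocycle with slope zero therefore vanishes. So a harmonic cocycle is determined by its slope.

We have $u\ne0$ almost surely. Otherwise $\xi=0$ on the invariant event $\{u=0\}$, and \eqref{eq:macro} would give $\E_\I n=0$ there. Hence $\Phi_k=\xi/(\ii u)$ is a harmonic cocycle with slope $k$. By uniqueness, it is real, linear in $k$ and independent of the subsequence. Define $D^\Gamma$ by
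\[
k\cdot D^\Gamma k=\frac{\E_\I\sum_ym_y\Phi_k(y)^2}{\E_\I n}.
\]
This is positive for $k\ne0$, because $\Phi_k$ does not vanish. Inserting $\xi=\ii u\Phi_k$ into \eqref{eq:macro} and using \eqref{eq:id} gives $u-1=-\frac u2\,k\cdot D^\Gamma k$. Thus $u=u^\Gamma$ for every subsequence.

It remains to show strong convergence. The formula for $u$ gives
\[
\frac12\,\E\sum_ym_y|\xi(y)|^2+\E[nu^2]=\E[nu].
\]
The right side is the limit of the right side of \eqref{eq:energy}. Since $m^\e\ge m$ and norms are weakly lower semicontinuous, each term on the left of \eqref{eq:energy} has a lower limit at least equal to its counterpart above. Hence $\E[n|U(0)|^2]\to\E[nu^2]$. Together with weak convergence, this gives $\E[n|U(0)-u|^2]\to0$. For neighbours $y$ of $0$, the claim follows because $U$ is bounded and $U(y)-U(0)\to0$ in probability.
\end{proof}

\section*{Appendix: notation}
\begin{center}
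\begin{tabular}{|l|l|l|}\hline
Symbol & Meaning & Defined in\\\hline
$\lambda,\ \rho,\ h$ & repulsion, density, external field & \eqref{eq:int}, \eqref{eq:weight}\\
$G,\ \pi,\ G_\infty$ & edges, their permutation, infinite loops & Section \ref{sec:res}\\
$\P^*,\ X^\e,\ \Pa$ & Palm measure, rescaled loop, its past & Section \ref{sec:res}\\
$G',\ (\Gamma,\F)$ & $G$ without red loops, either of the two pairs & Section \ref{sec:col}\\
$\Gamma^\e,\ m^\e,\ n^\e,\ J^\e$ & kept graph, multiplicities, degrees, currents & Section \ref{sec:col}\\
$x^*,\ \ell(x)$ & projection onto $V^\e$, radius of detours & Lemma \ref{lem:geo}\\
$U_\e,\ D^\Gamma$ & transform of the chain, its covariance & Proposition \ref{prop:hom}\\
$\Psi^\e$ & stream tensor & \eqref{eq:stream}\\\hline
\end{tabular}
\end{center}

\end{document}
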